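# T³ # T³ is not a Lagrangian submanifold of ℂ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected sum of two or more oriented surface bundles over the circle, each with b₁ ≥ 2, has no Lagrangian embedding in ℂ³. No monotonicity is assumed. This settles the case of T³ # T³ and, after passing to finite covers of the summands, every connected sum of hyperbolic 3-manifolds. The proof cuts and reconnects cyclic words in the potential that counts holomorphic discs.

## 1. Introduction

All 3-manifolds are closed, connected and oriented. The following is known about their Lagrangian embeddings in ℂ³.

- Such a Lagrangian has b₁ > 0 (Gromov [Gr]).
- A prime manifold embeds if and only if it is S¹ × Σ_g (Fukaya [F1], Irie [Ir]).
- Every N # (S¹ × S²) embeds (Ekholm–Eliashberg–Murphy–Smith [EEMS]).
- A monotone Lagrangian is a product S¹ × Σ_g (Damian [Da], Evans–Kędra [EK]).

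This leaves the connected sums without an S¹ × S² summand; see [F1, Problem 11.1], [Sm, Question 2.1] and [EK, Question 5]. S. Li [L2] recently excluded connected sums of aspherical spin manifolds in even dimensions. He describes the three-dimensional problem, including T³ # T³ and sums of hyperbolic manifolds, as wide open [L1, L2].

Let R(N) be the completion of ℝ[π₁N] at its augmentation ideal. Call N **admissible** if b₁(N) > 0 and H¹(π₁N; R(N)) = 0.

**Theorem 1.** *Let L = N₁ # ⋯ # N_k # Y, where k ≥ 2, each N_i is admissible, and Y is a rational homology sphere, possibly S³. No Lagrangian embedding of L in a closed symplectic six-manifold is Hamiltonian displaceable. In particular, L has no Lagrangian embedding in ℂ³.*

*Every surface bundle over the circle with b₁ ≥ 2 is admissible.*

**Corollary 2.** *Let k ≥ 2.*

1. *The manifold (S¹ × Σ_{g₁}) # ⋯ # (S¹ × Σ_{g_k}) has a Lagrangian embedding in ℂ³ if and only if some g_i = 0.*
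2. *Any hyperbolic N₁, …, N_k have finite covers whose connected sum has no Lagrangian embedding in ℂ³. The same then holds for all further finite covers.*

Part 1 uses [EEMS] for existence. Part 2 uses Agol's theorem [Ag], which gives fibred covers with b₁ ≥ 2. Theorem 1 does not cover every sum of aspherical manifolds. For example, it says nothing when a summand has b₁ = 1.

**Method.** Chas and Sullivan [CS] operate on families of unparametrised closed curves by cutting and reconnecting them at transverse coincidences. Our algebraic operations on cyclic words resemble theirs, if the words are pictured as disc boundaries crossing separating spheres. Cutting a closed curve w at its crossings with the sphere around N_i gives a signed sum f_i(w) of based loops. Reconnecting through a loop Z gives the closed curve [Z f_i(w)], which plays the role of their bracket.

Displaceability forces a certain complex, defined over a disc-deformed group algebra, to be acyclic. Each sphere can impose a new relation f_i(w) on that algebra. Because the curves have no base point, these relations have the form of Kirchhoff's law on a strongly connected graph. Section 3 shows that such relations never collapse an algebra. Sections 4 and 5 use reconnection to remove all remaining terms. Section 6 deduces that the complex is not acyclic.

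Noncommutative bounding cochains and their Jacobi algebras come from Cho–Hong–Lau [CHL], and the dg algebras we use come from Ginzburg [Gi]. Theorem 3 is a linear analogue of Adian's theorem on cycle-free presentations [Ad]. Its proof is a predimension argument in the style of Hrushovski.

## 2. Conventions and quoted results

### Algebra

Algebras are over ℝ. An algebra is **embeddable** if it embeds in a division algebra. Enveloping algebras are embeddable, and so are free products of embeddable algebras [Co].

We also use Malcolmson's theorem [Ma]. Let rk assign nonnegative integers to matrices over a ring, with

$$\operatorname{rk}0=0,\quad \operatorname{rk}1=1,\quad \operatorname{rk}BC\le\min(\operatorname{rk}B,\operatorname{rk}C),\quad \operatorname{rk}\begin{pmatrix}B&*\\0&C\end{pmatrix}\ge \operatorname{rk}B+\operatorname{rk}C,$$

and with equality in the last formula when ∗ = 0. Then rk is the rank under a homomorphism to a division ring.

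Put P = ℝ⟨⟨x₁, …, x_b⟩⟩. A **complete algebra** S is a quotient of such an algebra by a closed proper ideal. Its maximal ideal is S₊, and gr S refers to the powers of S₊. In the complete setting, ideals and spans are closed, maps are continuous, and tensor and free products are completed. All these spaces are linearly compact, so images are closed and surjections split linearly.

Write S_cyc = S/[S,S], and write [s] for the class of s. The cyclic derivative ∂_a : P_cyc → P sends a word to the sum of qp over its factorisations p x_a q.

For a space V, let V⟦T⟧ consist of the series Σ T^λ v_λ with real λ ≥ 0 and finitely many exponents in each bounded interval. Maps between such modules are series of continuous maps, and V⟦T⟧ ⊗ V′⟦T⟧ means (V ⊗ V′)⟦T⟧. **Reduction** means taking the coefficient of T⁰. The ideal generated by finitely many elements of P⟦T⟧ is their span under the two-sided action of (P ⊗ P)⟦T⟧.

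We use three standard homological facts.

**(H1)** By the perturbation lemma, a complex V⟦T⟧ is homotopy equivalent to a complex on H(V)⟦T⟧, where H(V) is the homology of the reduction.

**(H2)** For S = P/I, the sequence

$$0\to I/I^2\to (S\otimes S)^b\to S\otimes S\to S\to0$$

is exact. The first map is the Fox derivative, whose a-th component sends a word to the sum of p ⊗ q over its factorisations p x_a q. The second sends the a-th generator to x_a ⊗ 1 − 1 ⊗ x_a.

**(H3)** Let B be a dg algebra in homological degrees ≥ 0, either complete or connected for an additional grading. Call B a **resolution** of S = H₀B if H_{>0}B = 0. This holds whenever S ⊗^L_B ℝ ≃ ℝ. Indeed, a first nonzero H_nB with n > 0 would contribute H_nB ⊗_S ℝ ≠ 0 in degree n+1.

Following Anick [An], call elements f_j ∈ F₊ **inert** (or strongly free) if F⟨η_j⟩, with |η_j| = 1 and dη_j = f_j, is a resolution. Free products and adjoining generators preserve quasi-isomorphisms. Hence inert families imposed successively, or in different free factors, together form an inert family.

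### Floer theory

Let L be a spin Lagrangian in a closed symplectic manifold, and put H = H\*(L; ℝ). We use two properties of its filtered A∞ algebra, which is unique up to isomorphism [FOOO, Theorem A]. “Gapped” means that one discrete set of exponents serves for all arities.

**(F1)** [F2, Theorem 1.1] The algebra can be taken to be a gapped, strictly unital, curved structure (𝔪_n)_{n≥0} on H⟦T⟧ that is cyclic for the Poincaré pairing. Its reduction is a minimal model of the de Rham algebra. Each 𝔪_n is a sum of terms of degree 2 − n − μ, where the Maslov index μ is even.

**(F2)** [FOOO, Theorem F] After inverting T, the Floer bimodule of a pair of Lagrangians is Hamiltonian invariant up to homotopy equivalence. No bounding cochain is required, and the bimodule of (L, L) is the diagonal bimodule. Thus, if L is displaceable, some T^κ·id on the diagonal bimodule has a gapped null-homotopy.

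The book [FOOO] uses singular chains, and [F2] refines its construction using differential forms. As in [F2, Remark 1.1], we treat these as models of the same algebra. Statements (F1) and (F2) are our only input from holomorphic curves.

The null-homotopy may be taken to vanish whenever an algebra input is the unit. This is because normalised cochains include quasi-isomorphically into all cochains, classically for the reduction and then by (H1).

## 3. Kirchhoff relations

Let A₁, …, A_m, with m ≥ 2, be embeddable connected graded algebras with finite-dimensional graded pieces. Let F be their free product, and fix d ≥ 2.

For i ≠ j, let w_ij ∈ F_d be a combination of reduced words with first syllable in A_{i+} and last syllable in A_{j+}. Put w_ii = 0. Assume that the graph with an edge i → j whenever w_ij ≠ 0 is strongly connected. Set

$$f_i=\sum_j(w_{ij}-w_{ji}),\qquad S=F/(f_1,\dots,f_m).$$

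Note that Σ f_i = 0.

**Theorem 3.** *The elements f₁, …, f_{m−1} are inert, and S is embeddable.*

### 3.1 The Laplacian

Embed F in a division algebra 𝔻₀. Let 𝔻 = 𝔻₀(y₁, …, y_m), with central indeterminates y_j. Define

$$\Delta_{ij}=-w_{ij}y_j\quad(i\ne j),\qquad \Delta_{ii}=\sum_jw_{ij}y_j .$$

**Lemma 4.** *For every r, deleting row and column r from Δ leaves an invertible matrix. The left kernel of Δ is spanned by a vector (c_i) with all c_i ≠ 0.*

*Proof.* Number the vertices so that r comes first and every other vertex has an edge to an earlier one. Take the monomial valuation v that is trivial on 𝔻₀ and has v(y_j) = j. Suppose s ≠ 0, s_r = 0 and

$$\sum_jw_{ij}y_j(s_i-s_j)=0\qquad(i\ne r).$$

Let i be the first index minimising v(s_i), and let p be the first index with w_ip ≠ 0. Then p < i, so v(s_i − s_p) = v(s_i). The term j = p therefore has strictly smaller valuation than all the others, a contradiction.

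The rows of Δ sum to zero, so Δ has rank m−1. A left null vector with c_r = 0 vanishes by the first assertion. ∎

### 3.2 An Euler characteristic

Modules in this section are graded right S-modules, bounded below, with finite-dimensional pieces. A **marking of Q through degree n** consists of right 𝔻-vector spaces Qⁱ and linear maps Q_{≤n} → Qⁱ, v ↦ vⁱ, such that (va)ⁱ = vⁱa whenever a ∈ A_i and deg va ≤ n.

Let rk_i U be the dimension of the 𝔻-span of the image of U in Qⁱ. For l ≤ n put

$$\chi_l(Q)=\sum_i \operatorname{rk}_iQ_{\le l}-(m-1)\sum_{l-d<t\le l}\dim Q_t .$$

Submodules inherit markings. We mark Q/M by dividing each Qⁱ by the span of M_{≤n}. Then

$$\chi_n(M')=\chi_n(M)+\chi_n(M'/M)\qquad(M\subset M'\subset Q).\tag{1}$$

Write Q_{l,i} = (QA_{i+})_l. The image of this space in Qⁱ lies in the span of Q_{<l}. Hence

$$\chi_l(Q)-\chi_{l-1}(Q)\le\varepsilon_l(Q):=\dim Q_l-\sum_i\dim Q_{l,i}+(m-1)\dim Q_{l-d}.\tag{2}$$

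For u = (u₁, …, u_m), put z_j(u) = Σ_i (u_i − u_j) w_ij. Since Σ z_j(u) = Σ u_i f_i = 0, there is a complex

$$(Q_{l-d})^m/\text{diagonal}\ \xrightarrow{\ z\ }\ \bigoplus_jQ_{l,j}\longrightarrow Q_l .$$

Its Euler characteristic is ε_l(Q). Consequently

$$\varepsilon_l(Q)\le0\ \text{ if } Q \text{ is generated in degrees}<l \text{ and } z \text{ is injective in degree } l.\tag{3}$$

The last syllable of w_ij lies in A_{j+}. So z_j(u) has an image in Qʲ even when its degree is n+1: apply the marking before multiplying by that syllable.

**Lemma 5.** *Let u ∈ (Q_e)^m with u_r = 0, and let M be the submodule generated by the u_i. Suppose e+d−1 ≤ n and z_j(u) has zero image in Qʲ for all j ≠ r. Then*

*(a) χ_{e+d−1}(M) ≤ 0;*

*(b) χ_{e+d}(M) ≤ 0, provided e+d ≤ n.*

*Proof.* Let l = e+d−1 in case (a) and l = e+d in case (b). Take as unknowns 𝔻-linear functionals φ_i on the span of M_{≤l} in Qⁱ. For homogeneous v ∈ M, require the following to be independent of i:

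- φ_i(v), if e < deg v < e+d;
- in case (a), φ_i(v)c_i⁻¹, if deg v = e;
- in case (b), φ_i(v)y_i, if deg v = e+d.

This is a left 𝔻-linear system, and χ_l(M) is the number of unknowns minus the number of equations. It suffices to show that the only solution is zero.

For v ∈ M_e, multiplying by one syllable at a time gives

$$\varphi_j(vw_{ij})=\varphi_i(v)w_{ij}.$$

In case (b), the relations v f_j = 0 now give Σ_i φ_i(v)Δ_ij = 0. So in both cases φ_i(v) = φ(v)c_i on M_e, for some linear function φ. Using cΔ = 0, we get for j ≠ r

$$0=\varphi_j(z_j(u))y_j=\sum_i\big(\varphi(u_i)-\varphi(u_j)\big)c_iw_{ij}y_j=-\sum_i\varphi(u_i)c_i\Delta_{ij}.$$

Since u_r = 0, Lemma 4 gives φ(u_i) = 0 for all i. Thus every φ_i vanishes on M_e.

Each higher piece is spanned by elements va with a ∈ A_{i+} for some i. By induction on degree, φ_i(va) = 0. The equations then force all φ_j(va) = 0. ∎

### 3.3 Positivity

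Sorting words by their last syllable gives F₊ = ⊕_j F ⊗_{A_j} A_{j+}. This yields an exact sequence

$$(S^m/\text{diagonal})(-d)\xrightarrow{\ z\ }\bigoplus_jS\otimes_{A_j}A_{j+}\to S\to\mathbb R\to0.\tag{4}$$

Consider the following statement.

**(A_n)** If u ∈ (S_e)^m, e+d ≤ n, u_r = 0, and z_j(u) = 0 in S ⊗_{A_j} A_{j+} for all j ≠ r, then u = 0.

Assume (A_n) for every r. Then z is injective through degree n, and so is each map S ⊗_{A_r} A_{r+} → S. Thus Tor₁^{A_r}(S, ℝ) vanishes through degree n, and the minimal free A_r-cover S̃_r → S is bijective through degree n.

Mark S by the spaces S̃_r ⊗_{A_r} 𝔻. For this marking (2) is an equality. By (4),

$$\varepsilon_l(S)=0\quad(1\le l\le n),\qquad \chi_l(S)=1\quad(0\le l\le n).$$

**Lemma 6.** *For every n, statement (A_n) holds, and χ_n(M) ≥ 1 for every graded right ideal M with M_{≤n} ≠ 0.*

*Proof.* Statement (A₀) is vacuous. Assume (A_n). Among graded right ideals containing S_{>n} with M_{≤n} ≠ 0, choose M to minimise χ_n and, subject to that, to be maximal. Put Q = S/M. By (1),

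$$\chi_n(Q')>0\quad\text{for every nonzero submodule } Q'\subset Q.\tag{5}$$

We claim that z is injective for Q in all degrees l ≤ n. If not, take the largest l in which it fails. Lemma 5(b) gives a nonzero submodule Q′, generated in degree l−d, with χ_l(Q′) ≤ 0. By (2) and (3), χ_n(Q′) ≤ 0, contradicting (5).

It follows that χ_l(Q) is nonincreasing for 0 ≤ l ≤ n. Suppose Q ≠ 0, and let t be the lowest degree of M, so that 1 ≤ t ≤ n. Then χ_{t−1}(Q) ≤ χ_{t−1}(S) = 1. There are two cases.

- If M_t ∩ S_{t,i} ≠ 0 for some i, then a nonzero vector in the span of S_{<t} dies in Qⁱ. Hence χ_{t−1}(Q) ≤ 0.
- Otherwise Q_{t,i} ≅ S_{t,i} for all i. Then ε_t(Q) = −dim M_t < 0, and χ_t(Q) ≤ 0.

Both cases give χ_n(Q) ≤ 0, contradicting (5). So M = S, and the minimum is 1.

Finally, suppose u were a counterexample to (A_{n+1}). By Lemma 5(a) it would generate a right ideal M with M_{≤n} ≠ 0 and χ_n(M) ≤ 0, which we have just excluded. ∎

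### 3.4 Proof of Theorem 3

By Lemma 6, S is free over every A_j, and z in (4) is injective. For B = F⟨η₁, …, η_{m−1}⟩, the first three terms of (4) therefore compute S ⊗^L_B ℝ. Inertness follows from (H3).

Mark each finitely generated graded free module E by the spaces E ⊗_{A_i} 𝔻. For a graded map ψ between such modules, (1) gives

$$\chi_n(M)\ge\chi_n(\psi M)+\chi_n(M\cap\ker\psi).\tag{6}$$

Coordinate projections and Lemma 6 show that χ_n(M) ≥ 1 whenever M_{≤n} ≠ 0. Applying (6) to M ⊕ M′ → M + M′ shows that χ_n is submodular.

For a finite set X of homogeneous elements of E, consider the minimum of χ_n(M) over submodules M ⊃ X. For large n this is nonincreasing in n: take M generated in degrees ≤ n and apply (2) and (3). Let ϱ(X) be its eventual value. Then:

- ϱ is submodular, invariant under degree shifts, and monotone in the submodule generated by X;
- ϱ(X) ≥ ϱ(ψX) + ϱ(X ∩ ker ψ);
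- ϱ({s}) = 1 for every nonzero homogeneous s ∈ S.

Now let C be any matrix over S, with homogeneous components C_e. Let X_N be the set of columns of the block Toeplitz matrix (C_{s−t}), where 1 ≤ s ≤ N and t runs over all block rows that can be nonzero. These columns are homogeneous if row t is given degree t.

By submodularity and shift invariance, ϱ(X_{N+1}) − ϱ(X_N) is a nonincreasing sequence of nonnegative integers. So rk C = lim ϱ(X_N)/N is an integer.

Toeplitz matrices multiply as the original matrices do, after enlarging the window by a bounded amount. The three properties above therefore give Malcolmson's axioms for rk. For a nonzero element of S, the Toeplitz matrix is triangular, with its lowest homogeneous component on the diagonal. Such an element has rank 1, so the resulting homomorphism from S to a division ring is injective. ∎

## 4. Cutting and reconnecting

Let F be a free product of graded or complete algebras S_C, indexed by C ∈ 𝒞. Then F_cyc splits into a pure part and a mixed part. The mixed part consists of cyclically reduced words with at least two syllables, modulo rotation. Given a partition 𝒟 of 𝒞, a word is **𝒟-pure** if all its syllables belong to one part, and **𝒟-mixed** otherwise.

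Cut a mixed cyclic word w at each junction between syllables, and add the resulting words. Let w_{CC′} be the part of this sum that starts in S_C and ends in S_{C′}. Cutting is injective on the mixed part: closing up again multiplies a word by its number of syllables.

For J ⊂ 𝒞 put

$$f_J(w)=\sum_{C\in J,\ C'\notin J}(w_{CC'}-w_{C'C}),$$

and set f_J = 0 on pure words. Two facts follow directly from the definition.

**Reconnection.** Conjugating the factors in J by 1 − Z fixes every cyclic word that involves only J or only its complement. On other cyclic words,

$$w\longmapsto w-[Zf_J(w)]+\text{terms at least quadratic in } Z.\tag{7}$$

**Derivative formula.** If F = P and the factors are generated by disjoint sets of variables, a telescoping sum gives

$$f_J(w)=\sum_{a\text{ in }J}[x_a,\partial_aw].\tag{8}$$

**Proposition 7.** *Let the S_C be complete algebras with gr S_C embeddable, and let w ∈ F_cyc. After conjugating each S_C by an element of 1 + F₊, there are a partition 𝒟 of 𝒞 and a family 𝒥 of subsets of its parts such that:*

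1. *w is 𝒟-pure;*
2. *the indicator functions of the members of 𝒥 and 𝒟 form a basis of ℝ^𝒞;*
3. *for each D ∈ 𝒟, the elements f_J(w) with J ∈ 𝒥, J ⊂ D are inert in F_D = ∗_{C∈D} S_C, and the quotient has embeddable associated graded algebra.*

*If 𝒥 is empty, no conjugation is needed.*

*Proof.* We induct on n ≥ 2, starting from the discrete partition and 𝒥 = ∅. We maintain condition 2 and the following.

- The 𝒟-mixed part of w has order at least n.
- For J ∈ 𝒥, the part of w involving both J and its complement has order d_J < n.
- The degree d_J parts f̄_J of the f_J(w) with J ⊂ D are inert in gr F_D, and the quotient G_D is embeddable.

Write the degree n term of the 𝒟-mixed part as Σ w̄_𝓔, where w̄_𝓔 involves exactly the parts in 𝓔 ⊂ 𝒟.

Suppose w̄_𝓔 vanishes in (∗ G_D)_cyc. Then w̄_𝓔 = Σ_J [Z_J f̄_J], with deg Z_J = n − d_J > 0. By (7), conjugating by lifts of the 1 − Z_J removes it without changing lower degrees. Remove all such terms.

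Group the remaining sets 𝓔 into connected unions, joining two sets when they overlap. Each remaining w̄_𝓔 has a nonzero component in (∗ G_D)_cyc whose cyclic sequence of syllables visits all of 𝓔. Words with different sequences cannot cancel. So on each union, cutting produces elements w_{DD′} whose graph is strongly connected.

Apply Theorem 3 to the algebras G_D in each union. Merge the union into a single part, and add all but one of its former parts to 𝒥, with d_J = n. This completes the step.

There are finitely many mergers and the orders of the Z_J tend to infinity, so the conjugations converge. In the limit, w is 𝒟-pure.

Finally, filter F_D⟨⟨η_J⟩⟩ by giving η_J order d_J. Its associated graded algebra is a resolution of G_D. Hence it is itself a resolution, and gr H₀ = G_D. ∎

## 5. Deformed Jacobi algebras

**Theorem 8.** *Let Φ ∈ P_cyc⟦T⟧ have reduction Φ⁰ of order at least 3. Suppose that*

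$$P/(\partial_a\Phi^0)\cong R_1*\cdots*R_k,\qquad k\ge2,$$

*where each R_i ≠ ℝ, each gr R_i is embeddable, and every right-module map R_{i+} → R_i is left multiplication by an element of R_i.*

*Then there are finitely many ρ_j ∈ P⟦T⟧, with reductions ρ̄_j ∈ P₊², such that:*

1. *the ρ_j and the ∂_aΦ generate the same ideal after inverting T;*
2. *the algebra S = P/(ρ̄_j) has centre ℝ, and gr S is a domain;*
3. *a linear section S → P with 1 ↦ 1 identifies S⟦T⟧ with R = P⟦T⟧/(ρ_j).*

By the chain rule, changes of variables respect the ideal of cyclic derivatives. We may therefore change variables freely.

### Step 1. Splitting Φ⁰

Let I = (∂_aΦ⁰) ⊂ P₊². Choose the variables to lift minimal generators of the R_i. They fall into k blocks, P = ∗ P_i, and I is generated by the ideals I_i = ker(P_i → R_i). Write Φ⁰ = Σ Φ_i + Ψ, with Φ_i in block i and Ψ mixed. We will remove Ψ.

We have ∗ R_j = R_i ⊕ (R_i ⊗ U_i ⊗ R_i), where U_i is spanned by reduced words beginning and ending outside block i. For a in block i, the images of ∂_aΦ_i and ∂_aΨ lie in these two summands respectively. So both images vanish.

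Cut Ψ, take the words starting in block i, and map them to P_{i+} ⊗ U_i. The vanishing of ∂_aΨ says that the result is killed by the Fox derivative P_{i+} → (R_i ⊗ R_i)^{b_i} on the first factor. By (H2), this derivative has kernel I_i².

Choose splittings P_{i+} = V_i ⊕ I_i and I_i = V_i′ ⊕ I_i². We have shown that the cut of Ψ has no component with all syllables in the V's. It also has no component with first syllable in a V′ and all others in V's. By rotation invariance, the same is true when the single V′ is in any position. Every other component lies in I². Hence Ψ ∈ [I²].

It follows that ∂_aΨ ∈ P₊I + IP₊. By Nakayama's lemma, the elements r_a = ∂_a(Σ Φ_i) generate I.

Let 𝓘_s be the span of the classes [r_a p r_{a′} q] with ord p + ord q ≥ s. Then Ψ ∈ 𝓘₀. Given an error term in 𝓘_s, write it as Σ [r_a Z_a], with each Z_a in the span of such products p r_{a′} q. Substitute x_a ↦ x_a − Z_a.

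The linear change in Σ Φ_i cancels the error. Each new term contains either two Z's and a further factor of positive order, or one Z and a derivative of the old error. In both cases it lies in 𝓘_{s+1}. The iteration converges, so we may assume

$$\Phi^0=\sum_i\Phi_i,\qquad R_i=P_i/(r_a: a\text{ in block }i).$$

### Step 2. Resolving the factors

Let Γ_i be the complete free dg algebra on generators x_a, ξ_a (for a in block i) and τ_i, of degrees 0, 1 and 2, with

$$d\xi_a=r_a,\qquad d\tau_i=\sum_a[x_a,\xi_a].$$

We claim that Γ_i resolves R_i. Write r_a = Σ H_{aa′} x_{a′}. Since Σ x_a r_a = Σ r_a x_a, we also have r_{a′} = Σ x_a H_{aa′}. The complex computing R_i ⊗^L_{Γ_i} ℝ is

$$R_i\xrightarrow{\,p\mapsto(px_a)\,}R_i^{b_i}\xrightarrow{\,\cdot H\,}R_i^{b_i}\xrightarrow{\,(p_a)\mapsto\sum p_ax_a\,}R_i .$$

The first map is injective because R_i is a domain different from ℝ. If Σ p_a H_{aa′} = 0 for all a′, then x_a ↦ p_a defines a right-module map R_{i+} → R_i. By hypothesis, p_a = p x_a for some p. The remaining homology is ℝ in degree zero, by the presentation of R_i. The claim follows from (H3).

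### Step 3. Normalising the positive exponents

We process the positive exponents of Φ in increasing order. On reaching λ, we have a partition 𝒞 of the blocks, a family 𝒥 of subsets of its parts, and exponents 0 < λ_J < λ. They satisfy the following conditions.

(i) All coefficients below λ are 𝒞-pure.

(ii) The indicator functions of the members of 𝒥 and 𝒞 form a basis of ℝ^k.

(iii) No term below λ_J involves both J and its complement. Let f_J ∈ P be obtained by applying (8) to the coefficient of T^{λ_J}.

(iv) For each C ∈ 𝒞, the f_J with J ⊂ C are inert in ∗_{i∈C} R_i. The quotient S_C has embeddable gr S_C.

Initially 𝒞 is discrete and 𝒥 is empty.

Let w be the coefficient of T^λ. Apply Proposition 7 to its image in (∗ S_C)_cyc, obtaining a coarser partition 𝒟, and lift the conjugations to P. By (i), they fix all lower coefficients. The 𝒟-mixed part of w now vanishes in (∗ S_C)_cyc, so it equals

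$$\sum_a[Z_ar_a]+\sum_{J\in\mathcal J}[Z_Jf_J]$$

for some Z_a, Z_J ∈ P.

Substitute x_a ↦ x_a − T^λ Z_a. Then, for each J, conjugate the variables in J by 1 − T^{λ−λ_J} Z_J. By (iii) and (7), these changes remove the mixed part of w and fix all lower coefficients.

Replace 𝒞 by 𝒟, and add to 𝒥 the sets supplied by Proposition 7, with λ_J = λ. Conditions (i)–(iv) now hold for the next exponent.

We check convergence. The partition changes at most k−1 times. Between changes, processed coefficients stay fixed. Hence there is a fixed γ > 0 bounding below the gap from 0, and from each λ_J, to the next exponent of Φ. A step at λ makes all its other changes at exponents ≥ λ + γ. So only finitely many steps occur in any bounded interval. The orders λ and λ − λ_J of the substitutions tend to infinity, and their composite converges.

In the limit, all of Φ is 𝒞-pure, and (ii)–(iv) hold.

### Step 4. Flatness

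For a set J of blocks, put σ_J = Σ_{a in J} [x_a, ξ_a]. Define a dg algebra B over ℝ⟦T⟧ with generators x_a in degree 0, ξ_a and η_J in degree 1, and τ_J and τ_C in degree 2. Here J ∈ 𝒥 and C ∈ 𝒞. Set

$$d\xi_a=\partial_a\Phi,\qquad d\eta_J=T^{-\lambda_J}f_J(\Phi),\qquad d\tau_J=\sigma_J-T^{\lambda_J}\eta_J,\qquad d\tau_C=\sigma_C .$$

No negative exponents occur, by (iii). Formula (8) and the purity of Φ give d² = 0.

By (ii), a linear change of the τ's identifies the reduction of B with

$$\bar B=(\Gamma_1*\cdots*\Gamma_k)\langle\langle\eta_J\rangle\rangle,\qquad d\eta_J=f_J .$$

By Step 2 and (iv), this resolves S = ∗ S_C. The algebra gr S = ∗ gr S_C is embeddable, so it is a domain.

Take the ρ_j to be the dξ_a and the dη_J. Assertion 1 follows from (8). Assertion 3 follows from (H1), since H₀B = R.

### Step 5. The centre

The free resolution B̄ gives a free S-bimodule resolution of S of length three, with last map τ_i ↦ σ_{\{i\}}. Hence

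$$\operatorname{Ext}^3_{S\text{-}S}(S,S\otimes S)\cong\bigoplus_iS\otimes_{R_i}S .$$

Let z be central in S. Then z ⊗ 1 − 1 ⊗ z is central in the enveloping algebra of S and annihilates the bimodule S. It therefore annihilates this Ext group. So z ⊗ 1 = 1 ⊗ z in each S ⊗_{R_i} S.

Every word in f_J involves at least two blocks. Killing the variables outside block i thus defines a retraction p_i : S → R_i. Applying s ⊗ s′ ↦ s·p_i(s′) gives z = p_i(z) for all i. Since k ≥ 2, we conclude that z = p₁p₂(z) ∈ ℝ. This proves Theorem 8. ∎

## 6. Proof of Theorem 1

Oriented 3-manifolds are spin. A compact Lagrangian in ℂ³ can be rescaled into a displaceable Darboux ball in a closed symplectic manifold. So it suffices to derive a contradiction from a displaceable embedding of L.

### The coefficient algebra

Choose a basis e_a of H¹, with dual basis eᵃ of H², and put **x** = Σ x_a e_a with noncommuting x_a. Define

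$$\Phi=\sum_{n\ge0}\frac1{n+1}\langle\mathfrak m_n(\mathbf x,\dots,\mathbf x),\mathbf x\rangle\in P_{\rm cyc}[\![T]\!].$$

Parity and cyclicity in (F1) give

$$\sum_n\mathfrak m_n(\mathbf x,\dots,\mathbf x)=\sum_a(\partial_a\Phi)\,e^a+W\cdot1\tag{9}$$

for some W ∈ P⟦T⟧.

The reduction is minimal, so Φ⁰ has order at least 3. Chen's theorem [Ch] identifies the dual of H⁰ of the bar construction of the de Rham algebra with the completed group algebra. In the minimal model this reads

$$P/(\partial_a\Phi^0)\cong R(L)=R(N_1)*\cdots*R(N_k).$$

Here we used R(Y) = ℝ.

Each gr R(N_i) is an enveloping algebra [Qu], and hence is embeddable. A right-module map φ : R(N_i)₊ → R(N_i) gives the cocycle g ↦ φ(g−1). This cocycle is a coboundary by admissibility, since inversion exchanges the left and right actions. So φ is a left multiplication. Theorem 8 therefore applies, and gives R and S.

Over R, the right side of (9) is W·1. The A∞ relation and strict unitality then give [W, x_a] = 0 in R. Subtract from W ∈ S⟦T⟧ its scalar component. The leading coefficient of a nonzero remainder would be a nonzero central element of S₊. Hence **W is a scalar**.

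### The Floer complex

Let M = (R ⊗ R)[T⁻¹], with its outer bimodule structure. On K = H ⊗ M define

$$\delta(v)=\sum_{p,q\ge0}\mathfrak m_{p+q+1}(\mathbf x^{\otimes p},v,\mathbf x^{\otimes q}).$$

The A∞ relations say that δ² is, up to sign, the commutator with W. Thus δ² = 0.

Insert **x** in the same way into the normalised null-homotopy from (F2). The terms containing (9) vanish, so we obtain a null-homotopy of T^κ·id on K. Hence **K is acyclic**.

Grade K by the degree in H. Strict unitality shows that δ maps K⁰ into K¹. So δ = δ₁ + δ₋₁ + δ₋₃, where subscripts denote degrees. By unitality and cyclicity, (K, δ₁) is, up to signs,

$$M\xrightarrow{\ \mu\mapsto([x_a,\mu])\ }M^b\xrightarrow{\ \operatorname{Hess}\Phi\ }M^b\xrightarrow{\ (\mu_a)\mapsto\sum[x_a,\mu_a]\ }M .\tag{10}$$

The first map is injective. Indeed, take the leading T-coefficient of an element of its kernel, then the lowest term of that in gr S ⊗ gr S, and then the component of largest left degree. This component is killed by left multiplication by x_a. It is therefore zero, because gr S is a domain.

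Now exchange the two tensor factors of M. By symmetry of the Hessian, the middle map of (10) becomes the Fox derivative of the relations ∂_aΦ. The last map becomes the second map in (H2).

The complex

$$\bigoplus_jR\otimes R\to(R\otimes R)^b\to R\otimes R\to R\to0$$

formed from the relations ρ_j has exact reduction, by (H2). So it is exact, by (H1). After inverting T, the Fox derivatives of the ρ_j and of the ∂_aΦ span the same submodule. Consequently

$$H^0(K,\delta_1)=0,\qquad H^2(K,\delta_1)=0,\qquad H^3(K,\delta_1)=R[T^{-1}]\ne0 .$$

Choose v₃ ∈ K³ outside δ₁K². The element δ₋₁v₃ ∈ K² is δ₁-closed, so it equals −δ₁v₁ for some v₁ ∈ K¹. Then δ(v₃ + v₁) is a closed element of K⁰, and is therefore zero.

The degree-three component of any δ-boundary lies in δ₁K². So v₃ + v₁ is a cycle that is not a boundary. This contradicts the acyclicity of K.

### Surface bundles are admissible

Let π₁N = G ⋊ ⟨z⟩, where G is the fibre group, and suppose b₁(N) ≥ 2. Let U be the closure of the image of ℝ[G] in R(N), and put s = z − 1. The Poincaré–Birkhoff–Witt theorem for the Malcev Lie algebra gives R(N) = ∏_{n≥0} U sⁿ as a left G-module.

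Since b₁ ≥ 2, the image of G in R(N) is nontrivial. As R(N) is a domain, R(N)^G = 0. Hence H¹(π₁N; R(N)) injects into the z-invariants of

$$H^1(G;R(N))=V[[s]],\qquad V=H^1(G;U).$$

Here z acts as (1+s)φ, where φ is induced by conjugation.

Because G is finitely generated, V is the inverse limit of the finite-dimensional spaces V_n = H¹(G; U/(U ∩ R(N)₊ⁿ)), and φ acts on each of them. The determinant of (1+s)φ − 1 on V_n is a nonzero polynomial in s, as one sees by setting s = −1. So this operator is injective on every V_n[[s]]. There are thus no nonzero invariants, and N is admissible. ∎
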